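# Lipschitz smoothing of codimension-one laminations in all dimensions except four and five

Claude

*Autonomous unpublished manuscript*

**Abstract.** Calegari proved that a topological surface lamination of a 3-manifold is isotopic to one with smooth, continuously varying leaves. We prove that every codimension-one topological lamination of a smooth $n$-manifold, $n\neq4,5$, is carried by an arbitrarily small isotopy to one with smooth leaves whose tangent planes, and all higher jets, are locally Lipschitz. The statement fails for $n=4,5$, and "Lipschitz" cannot be replaced by "$C^1$". In dimension four it holds for a suitable smooth structure near the lamination. Hence a closed connected topological 4-manifold has a codimension-one foliation if and only if it is smoothable and has Euler characteristic zero.

## 1. Introduction

Manifolds are Hausdorff, second countable and, unless stated otherwise, without boundary. Smooth means $C^\infty$. We write $n=p+1\ge2$.

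A *lamination* of an $n$-manifold $M$ is a closed subset $\Lambda$ covered by charts $O\cong\mathbb R^p\times\mathbb R$ of $M$ in which $\Lambda\cap O=\mathbb R^p\times T$, with $T\subset\mathbb R$ closed. The sets $\mathbb R^p\times t$, $t\in T$, are *plaques*, and changes of chart must locally preserve plaques. If $\Lambda=M$, it is a *foliation*. Thus all laminations and foliations here are topological and of codimension one. We assume neither compactness nor orientability.

Given a smooth structure, we use two notions of smoothness.

* $\Lambda$ is *regular* on an open set if the plaques there are smooth submanifolds and, for each $k$, the $k$-jet of the plaque through $x$ is continuous in $x\in\Lambda$. This is the usual class $C^{\infty,0}$.
* $\Lambda$ is *Lipschitz regular* if near each of its points there are smooth coordinates in which the plaques are graphs of smooth functions $v_t(y)$, indexed by real numbers $t$, with
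$$|v_t(y)-v_s(y)|\ge c\,|t-s|,\qquad |\partial_y^\alpha(v_t-v_s)(y)|\le C_\alpha|t-s| \tag{1}$$
for some $c>0$ and every multi-index $\alpha$.

Condition (1) implies that holonomy is locally bi-Lipschitz and that every jet of the leaf through $x$ is locally Lipschitz in $x$. In particular, the tangent field of a Lipschitz regular foliation is uniquely integrable, which can fail for regular foliations.

### Previous results

Calegari [C] proved that every lamination of a 3-manifold is isotopic to a regular one. Also in dimension three, Kazez and Roberts [KR, Theorem 4.1] showed that a $C^{1,0}$ foliation is isotopic to a regular one with a $C^0$-close tangent field. Massoni and Zung [MZ, Lemma 5.1] smoothed the leaves of a foliation while keeping it transverse to a given smooth flow. These results produce continuous tangent fields.

In higher dimensions, Bowden [B, §2] remarks that the relation between the various smoothness conditions is unclear. A single bicollared hypersurface can be smoothed for $n\ge6$ by the product structure theorem of Kirby and Siebenmann [KS]. Espinar and Rosenberg [ER] observe that an exotic 4-torus, if one exists, has topological foliations by hyperplanes but no $C^1$ ones.

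In the transverse direction, Deroin, Kleptsyn and Navas [DKN] proved that countable groups of homeomorphisms of the circle or interval are conjugate to groups of bi-Lipschitz homeomorphisms.

### New results

Fix a metric on $M$ and a continuous function $\varepsilon:M\to(0,\infty)$. An *$\varepsilon$-isotopy* is an ambient isotopy $h_s$ with $h_0=\mathrm{id}$ and $d(h_s(x),x)<\varepsilon(x)$.

**Theorem A.** *Let $\Lambda$ be a lamination of a smooth $n$-manifold, $n\ne4,5$. For every $\varepsilon$, an $\varepsilon$-isotopy carries $\Lambda$ to a Lipschitz regular lamination. The latter extends to a Lipschitz regular foliation of an open neighbourhood.*

This strengthens Calegari's conclusion for $n=3$ and extends it to every $n\ge6$. The gain in regularity holds in all dimensions.

**Theorem B.** *If $\Lambda$ is already regular, the conclusion of Theorem A holds for every $n$. If moreover $\Lambda$ is a foliation of a closed manifold, the new tangent field can be taken arbitrarily $C^0$-close to the old one.*

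**Theorem C.** *Every lamination of a topological 4-manifold is Lipschitz regular for some smooth structure on an open neighbourhood. A closed connected topological 4-manifold has a foliation if and only if it is smoothable and has Euler characteristic zero.*

For example, $E_8\#5(S^1\times S^3)$ has Euler characteristic zero but no foliation. So Thurston's existence theorem [T2] fails for topological 4-manifolds.

Theorem A is sharp in both dimension and regularity.

**Theorem D.** *(a) For $n=4$ and $n=5$ there is a foliation of a closed smooth $n$-manifold with a compact leaf that no ambient isotopy makes smooth.*

*(b) For every $n\ge3$ there is a foliation of a closed smooth $n$-manifold that is not homeomorphic to any foliation with a $C^1$ tangent field.*

The obstructions in Theorem D are classical, and (b) is a known consequence of [T1].

To smooth the leaves, we cut a chart into thin slabs along finitely many plaques. We smooth those plaques and then regard each slab as a concordance between smooth structures on its faces (§4). To obtain (1), we mollify along a transverse line field with respect to a quasi-invariant measure (§5). Convex interpolation between graphs is borrowed from [KR]. The measure comes from Deroin's weighted-sum proof of the theorem of [DKN], reproduced in [N, §I].

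## 2. Conventions and quoted results

"Near $X$" means on an open neighbourhood of $X$. If $h$ is an open embedding, $h^*\sigma$ is the pulled-back smooth structure. Smooth structures given near the members of a locally finite family of closed sets, and agreeing near their intersections, glue to a structure near the union.

The *height* on $\mathbb R^p\times\mathbb R$ is the last coordinate. The *width* of a map $e$ between subsets of $\mathbb R^p\times\mathbb R$ is $\sup|\mathrm{pr}_{\mathbb R^p}e(x,t)-x|$. We write $D_r\subset\mathbb R^p$ for the closed ball of radius $r$ about $0$, and $I$ for a compact interval. A smooth structure is a *product* where it has the form $\rho\times(\text{standard})$, with $\rho$ a smooth structure on an open subset of the first factor.

We use the following four results.

**(EK) Extension of small embeddings** [EK, Theorem 5.1]. Let $X$ be a manifold, possibly with boundary, and let $A\subset V\subset X$ with $A$ compact and $V$ open. To each open embedding $e:V\to X$ close enough to the inclusion one can assign, continuously in $e$, a homeomorphism $\bar e$ of $X$ with $\bar e=e$ on $A$. The supports lie in a fixed compact set, and the inclusion is assigned the identity.

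**(CI) Concordance implies isotopy** [KS, Essay I, Theorem 4.1]. Let $\dim W\ge5$, and let $\Gamma$ be a smooth structure on $W\times[0,1]$ restricting to $\Sigma$ on $W\times0$. Let $A,D\subset W$ be closed, with $\Gamma=\Sigma\times[0,1]$ near $A\times[0,1]$, and let $O\supset D$ be open. For every $\varepsilon$ there is an $\varepsilon$-isotopy $H_s$ of $W\times[0,1]$ with $H_1^*\Gamma=\Sigma\times[0,1]$ near $D\times[0,1]$. It is fixed on $W\times0$, near $A\times[0,1]$, and outside $O\times[0,1]$.

**(PS) Local product structure** [KS, Essay I, Theorem 5.2, combined with Theorem 4.1]. Let $p\ge5$, let $A\subset D\subset\mathbb R^p$ be compact, and let $\sigma$ be a smooth structure on $\mathbb R^p\times\mathbb R$ that is a product near $A\times0$. For each open $O\supset(D\setminus A)\times0$ there is a homeomorphism $k$, equal to the identity outside $O$, such that $k^*\sigma$ is a product near $D\times0$.

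**(LD) Low dimensions** [Mo, Mu, H; see also KS, Essay V]. Let $A$ be a closed subset of a manifold of dimension at most three. A smooth structure given near $A$ agrees near $A$ with a global one. If two global structures agree near $A$, then for every $\varepsilon$ some $\varepsilon$-isotopy, fixed near $A$, ends at a diffeomorphism from the first to the second.

We also use the Alexander isotopy $x\mapsto s\,g(x/s)$, which joins the identity to any compactly supported homeomorphism $g$ of Euclidean space. It has compact support and does not increase the maximal displacement.

## 3. Collars, graphs and charts

The first lemma is the standard local uniqueness of collars.

**Lemma 1.** *Let $W\subset\mathbb R^p$ be open, $D\subset W$ compact, and $Z\subset W\times[0,\infty)$ closed. Let $c$ be an open embedding of a neighbourhood of $D\times0$ into $W\times[0,\infty)$ that is the identity on the boundary and near $Z\cap(D\times0)$. Then $c$ agrees near $D\times0$ with a homeomorphism $k$ of $W\times[0,\infty)$ fixing $W\times0$. The support of $k$ can be taken compact, disjoint from $Z$, and in any given neighbourhood of $D\times0$.*

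*Proof.* Extend $c$ by the identity to negative heights. Choose a compact $D'\subset D$ such that $D'\times0$ misses $Z$ and $c$ is the identity near $(D\setminus D')\times0$. Let $u$ be a homeomorphism of $W\times\mathbb R$, supported in a small neighbourhood of $D'\times0$, that moves points vertically downwards and moves every point of $D'\times0$.

Put $k=(cu^{-1}c^{-1})u$, where the conjugate is extended by the identity. Then $k$ is the identity at heights $\le0$, and is supported in $\operatorname{supp}u\cup c(\operatorname{supp}u)$. For $x\in D$, the map $c$ is the identity near $u(x,0)$. Hence $k=c$ near $(x,0)$. ∎

**Lemma 2.** *Let $\Lambda=\mathbb R^p\times T$ be regular for a smooth structure on an open set $U$. Let $t_0\in T$, and let $V\Subset V^+$ be open sets with $V^+\times t_0\subset U$. Give $V^+$ the smooth structure of this plaque. Let $\tau:V^+\times(-c,c)\to U$ be a smooth tubular neighbourhood with $\tau(y,0)=(y,t_0)$, whose positive side is $t>t_0$.*

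*Then there are an open interval $J\ni t_0$ and smooth functions $u_t$ on $V$, for $t\in T\cap J$, such that:*

1. *the points $\tau(y,u_t(y))$ have height $t$ and fill a neighbourhood of $V\times t_0$ in $\Lambda$;*
2. *$t\mapsto u_t$ is continuous into $C^\infty(V)$, and $u_t\to u_{t_0}=0$ uniformly as $t\to t_0$;*
3. *if $s<t$ then $u_s<u_t$, and $\tau(y,z)$ has height in $(s,t)$ whenever $u_s(y)<z<u_t(y)$.*

*Proof.* Take $V\Subset V'\Subset V''\Subset V^+$. For $t\in T$ close to $t_0$, the set $V''\times t$ lies in the tube and is transverse to its fibres. Projection along the fibres gives a local homeomorphism $V''\to V^+$ uniformly close to the inclusion.

All preimages of a point $y\in V'$ lie in a small ball about $y$. On this ball the local degree is a constant $\pm1$, and the total degree over $y$ is $1$. So there is exactly one preimage. This defines a smooth function $u_t$ on $V'$. Uniqueness and compactness make $u_t(y)$ continuous in $(y,t)$, and continuity of jets then gives (2).

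A sufficiently short fibre meets each plaque at most once, and only at the points just constructed. This gives (1). Statement (3) follows from the intermediate value theorem for the height along such a fibre. ∎

The next lemma extends a partial chart of a lamination. It is needed because two charts need not be compatible in the gaps between plaques.

**Lemma 3.** *Let $A\subset V\subset\mathbb R^p$ with $A$ compact and $V$ open, and let $\eta>0$. There is $\delta>0$ with the following property.*

*Let $T\subset I$ be closed and contain $\partial I$. Let $e:V\times I\to\mathbb R^p\times I$ be an open embedding of width $<\delta$. Suppose $e(V\times t)\subset\mathbb R^p\times t$ for $t\in T$, and $e(V\times G)\subset\mathbb R^p\times G$ for each component $G$ of $I\setminus T$. Then $e$ agrees on $A\times I$ with a homeomorphism $E$ of $\mathbb R^p\times I$, of width $<\eta$, that preserves $\mathbb R^p\times t$ for all $t\in T$.*

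*Proof.* We first treat one gap.

*Claim.* Given $A'\subset V'\subset\mathbb R^p$, compact and open respectively, and $\eta'>0$, there is $\delta'>0$ such that the following holds. Let $c:V'\times[0,1]\to\mathbb R^p\times[0,1]$ be an open embedding of width $<\delta'$ that fixes $V'\times0$ pointwise and maps $V'\times1$ to height $1$. Then there is a homeomorphism $H$ of $\mathbb R^p\times[0,1]$, of width $<\eta'$ and fixing both faces pointwise, such that $H^{-1}c$ preserves height on $A'\times[0,1]$.

To prove this, let $A''\subset V'$ be a compact neighbourhood of $A'$. Extend $c$ by the identity to $V'\times[-L,1]$. After rescaling $[-L,1]$ to unit length, $c$ moves heights by at most $1/(L+1)$. So for large $L$ and small $\delta'$, (EK) gives a compactly supported homeomorphism $\bar c$ of $\mathbb R^p\times[-L,1]$, of width $<\eta'/2$, equal to $c$ on $A''\times[-L,1]$.

Choose a continuous $b:\mathbb R^p\to[-L,0]$ that is $0$ on the $\delta'$-neighbourhood of $A'$ and $-L$ outside $A''$. The region $X=\{(x,t):b(x)\le t\le1\}$ is preserved by $\bar c$, because $\bar c$ is the identity on its complement. Let $r:\mathbb R^p\times[0,1]\to X$ be the homeomorphism that is increasing and affine on each vertical segment. Then $c'=r^{-1}\bar c\,r$ has width $<\eta'/2$, preserves both faces, and equals $c$ on $A'\times[0,1]$.

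Let $g_0,g_1$ be the restrictions of $c'$ to the faces. Join them through the identity by Alexander isotopies, obtaining a path $g_t$, and put $\hat g(x,t)=(g_t(x),t)$. Then $H=c'\hat g^{-1}$ proves the Claim.

Now choose open sets $A\subset V_3\Subset V_2\Subset V_1\Subset V$ and a compact neighbourhood $A'\subset V_2$ of $\overline{V_3}$. For $s\in T$ write $e(x,s)=(e_s(x),s)$. If $\delta$ is small, then $e_s(V_3)\subset A'$ and, by a degree argument, $e_s(V_1)\supset V_2$. For each component $(s,s')$ of $I\setminus T$ define
$$c_s(x,t)=e(e_s^{-1}(x),t),\qquad (x,t)\in V_2\times[s,s'].$$
These maps have width $<2\delta$. By uniform continuity of $e$ on $\overline{V_1}\times I$, their widths tend to zero with $s'-s$.

For small $\delta$, the Claim gives homeomorphisms $H_s$ of $\mathbb R^p\times[s,s']$ whose widths are uniformly small and tend to zero with $s'-s$. Together with the identity on $\mathbb R^p\times T$, they therefore form a homeomorphism $H$ of $\mathbb R^p\times I$.

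On $V_3\times I$ we have $H^{-1}e(x,t)=(e'_t(x),t)$, where $e'_t$ is a continuous family of open embeddings close to the inclusion. Apply (EK) to $A\subset V_3$ and put $E(x,t)=H(\overline{e'_t}(x),t)$. Its width is $<\eta$ if $\delta$ is small enough, independently of $I$ and $T$. ∎

## 4. Smoothing the leaves

Throughout this section $p\ne4$. For $p\ge5$ we modify a global smooth structure by homeomorphisms. For $p\le3$ we construct a smooth structure on larger and larger sets.

**Lemma 4 (one plaque).** *Let $\sigma$ be a smooth structure near a closed set $N\subset\mathbb R^p\times\mathbb R$, and suppose $P=\mathbb R^p\times a$ is a smooth submanifold near $N\cap P$. There is a structure $\sigma'$ near $N\cup(D_5\times a)$, equal to $\sigma$ near $N$, for which $P$ is smooth near $D_5\times a$. For $p\ge5$ we assume that $\sigma$ is global, and then $\sigma'=h^*\sigma$ for a compactly supported homeomorphism $h$.*

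*Proof.* Write $N\cap(D_5\times a)=A\times a$. Apply Lemma 1 to the two halves of a smooth tubular neighbourhood of $P$ near $A\times a$. This gives a homeomorphism $k$ fixing $P$ pointwise such that $k^*\sigma$ is a product $\rho\times\mathbb R$ near $A\times a$.

If $p\le3$, use (LD) to extend $\rho$ from a neighbourhood of $A$ to $\mathbb R^p$. Glue $k_*(\rho\times\mathbb R)$ near $D_5\times a$ to $\sigma$ near $N$.

If $p\ge5$, enlarge $A$ to a compact neighbourhood $A^+$ in $D_5$ such that $k^*\sigma$ is a product near $A^+\times a$. Choose a bounded open $O\supset(D_5\setminus A^+)\times a$ whose closure misses $k^{-1}(N)$. By (PS) there is $k'$, the identity outside $O$, with $(kk')^*\sigma$ a product near $D_5\times a$. Take $h=kk'k^{-1}$. ∎

**Lemma 5 (one slab).** *Let $W\subset\mathbb R^p$ be open, $A\subset W$ relatively closed, and $D\subset W$ compact. Let $\Gamma$ be a smooth structure with boundary, defined near $(W\times\partial I)\cup(A\times I)$ in $W\times I$, that is a product near $A\times I$. For $p\ge5$ assume that $\Gamma$ is defined on all of $W\times I$.*

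*There is a compactly supported homeomorphism $k$ of $W\times I$, fixed on $W\times\partial I$ and near $A\times I$, and a smooth structure $\Gamma'$ on $W\times I$, such that:*

* *the height is a $\Gamma'$-smooth submersion near $D\times I$;*
* *$\Gamma'=k^*\Gamma$ near $(D\times\partial I)\cup(A\times I)$, and everywhere if $p\ge5$.*

*Proof.* Take $I=[0,1]$, and let $\Sigma_0,\Sigma_1$ be the structures on the two faces.

Let $p\ge5$. Apply (CI) to a compact neighbourhood $D'$ of $D$, with $O$ relatively compact. Let $g_s$ be the restriction of $H_s$ to $W\times1$. Choose the isotopy so small that $g_s^{-1}(D)\subset D'$ for all $s$. Put $\hat g(x,t)=(g_t(x),t)$ and $k=H_1\hat g^{-1}$. Then $k$ fixes both faces, and $k^*\Gamma=\hat g_*(\Sigma_0\times I)$ near $D\times I$. Since $\hat g$ preserves height, the height is a smooth submersion there.

Let $p\le3$. Choose $\Gamma$-smooth collars of the faces that are standard near $A\times\partial I$. Lemma 1, with $Z=A\times I$, gives $k$ such that $k^*\Gamma=\Sigma_i\times I$ near $D\times i$, for $i=0,1$. By (LD) there is an isotopy $g_t$ of $W$, fixed near $A$, from the identity to a diffeomorphism $(W,\Sigma_0)\to(W,\Sigma_1)$. Take it stationary near $t=0,1$, and put $\Gamma'=\hat g_*(\Sigma_0\times I)$, with $\hat g$ as above. ∎

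**Proposition 6 (one chart).** *Let $\Lambda=\mathbb R^p\times T$. Let $C\subset\Lambda$ be closed and $K\subset\Lambda$ compact. Let $\sigma$ be a smooth structure, defined near $C$, for which $\Lambda$ is regular near $C$.*

*There is a structure $\sigma'$ for which $\Lambda$ is regular near $C\cup K$, and which equals $\sigma$ near the part of $C$ outside some compact set. For $p\ge5$ we assume that $\sigma$ is global, and then $\sigma'$ is the pullback of $\sigma$ by a compactly supported homeomorphism of $\mathbb R^n$.*

*Proof.* Rescale so that $K\subset D_1\times(-1,1)$. Choose a closed neighbourhood $N$ of $C$ near which $\sigma$ is defined and $\Lambda$ is regular.

**Step 1: choose the slabs.** Fix $t_0\in T\cap[-1,1]$. Put $Q=\{x\in D_5:(x,t_0)\in C\}$, and let $Q_r$ be its closed $r$-neighbourhood in $\mathbb R^p$. Choose $\eta\in(0,1)$ with $Q_{5\eta}\times t_0\subset\operatorname{int}N$, and put $V=\operatorname{int}Q_{4\eta}$. If $Q$ is empty, so are these sets, and the maps $E$ and $f$ below are taken to be the identity.

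Apply Lemma 2 with a tube $\tau$ inside $\operatorname{int}N$. For $a<b$ in $T\cap J$, extend $t\mapsto u_t$ affinely over the gaps of $T$ in $[a,b]$, and define
$$e:V\times[a,b]\to\mathbb R^p\times[a,b],\qquad e(y,t)=\tau(y,u_t(y)).$$
By Lemma 2 and invariance of domain, $e$ is an open embedding that respects plaques and gaps as in Lemma 3. Its width tends to zero as $a,b\to t_0$. Shrink $J=J(t_0)$ so that:

* $C\cap(D_5\times J)\subset Q_\eta\times J$;
* every such $e$ has width less than the $\delta$ given by Lemma 3 for $Q_{3\eta}\subset V$ and $\eta$.

Take a fine partition of $[-1,1]$, and replace each closed subinterval meeting $T$ by the convex hull of its intersection with $T$. This covers $T\cap[-1,1]$ by finitely many intervals $[a_j,b_j]$, possibly single points. They have endpoints in $T$ and disjoint interiors, and each lies in some $J(t_0)$.

**Step 2: smooth the faces.** Apply Lemma 4 successively at each endpoint height, each time adding the discs already treated to the protected closed set. We may then assume that the plaques at heights $a_j,b_j$ are smooth near $D_5\times a_j$ and $D_5\times b_j$. We keep the name $\sigma$. It has not changed near $N$, so the data of Step 1 remain valid.

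**Step 3: smooth a slab.** Fix $I=[a,b]=[a_j,b_j]$ with $a<b$, together with its data from Step 1. Put $S=\mathbb R^p\times I$. Lemma 3 gives a homeomorphism $E$ of $S$, of width $<\eta$, that preserves each plaque and equals $e$ on $Q_{3\eta}\times I$.

Let $\rho$ be the smooth structure on $V$ coming from the plaque at $t_0$. Choose a compactly supported $\rho$-smooth function $\beta:V\to[0,1]$ equal to $1$ on $Q_{3\eta}$. Put
$$\ell_t=\frac{(b-t)u_a+(t-a)u_b}{b-a},\qquad v_t=(1-\beta)u_t+\beta\ell_t .$$
The family $v_t$ is strictly increasing and continuous into $C^\infty(V)$, with $v_a=u_a$ and $v_b=u_b$. So the formula
$$f(\tau(y,u_t(y)))=\tau(y,v_t(y)),$$
extended by the identity, defines a homeomorphism $f$ of $S$. It fixes $\partial S$ and has compact support in $S\cap\operatorname{int}N$. The formula also shows:

$(*)$ Within $\operatorname{int}N$, the plaques of $f(\Lambda\cap S)$ are smooth, and their jets are continuous on $f(\Lambda\cap S)$.

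Let $W=\operatorname{int}D_4$ and $A=Q_{2\eta}\cap W$. The set $fE(W\times\partial I)$ lies in the faces smoothed in Step 2. Hence $\Gamma=(fE)^*\sigma$ is a smooth structure with boundary on its domain in $W\times I$. Near $A\times I$ we have $fE(y,t)=\tau(y,\ell_t(y))$. This is a smooth embedding for $\rho\times I$, since $\partial_t\ell_t>0$. Thus $\Gamma$ is a product near $A\times I$.

Apply Lemma 5 with $D=D_2$, obtaining $k$ and $\Gamma'$. Extend $k$ by the identity and put
$$h=fEkE^{-1}\quad\text{on }S.$$
Then $h$ has compact support and fixes $\partial S$, and $E^*h^*\sigma=k^*\Gamma$ over $W\times I$. Since $E$ has width $<\eta<1$,
$$C\cap E(W\times I)\subset E(A\times I),\qquad K\cap S\subset E(D_2\times I). \tag{2}$$
In particular, $h=f$ near $C\cap S$ in $S$.

**Step 4: assemble.** Do this in every slab, and extend $h$ by the identity to $\mathbb R^n$.

For $p\ge5$, put $\sigma'=h^*\sigma$. For $p\le3$, use $h^*\sigma$ near $C$ and near the discs smoothed in Step 2, and use $E_*\Gamma'$ near $E(D_2\times I)$ within each slab. These prescriptions agree near the intersections, by Lemma 5 and (2). So they define a structure $\sigma'$ near $C\cup K$.

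The lamination $\Lambda$ is a finite union of closed sets of plaques: the sets $\Lambda\cap(\mathbb R^p\times[a_j,b_j])$ and the set $\Lambda\cap\{|t|\ge1\}$. It suffices to check smoothness of plaques and continuity of jets on each of these separately.

The last set misses $K$ and is fixed by $h$, so it remains regular near $C$. A degenerate slab is a single plaque fixed by $h$, and it is smooth near $C\cup K$.

Consider a nondegenerate slab $S$. Near $C\cap S$ the assertion follows from $(*)$, because $h=f$ there and $f(C\cap S)\subset\operatorname{int}N$. Near $K\cap S$, the plaques are level sets of $\text{height}\circ E^{-1}$. This function is a $\sigma'$-smooth submersion on $S$, up to and including the boundary, so its level sets have continuous jets. ∎

**Proposition 7.** *Let $\Lambda$ be a lamination of an $n$-manifold $M$.*

1. *If $n\le4$, then $\Lambda$ is regular for some smooth structure near $\Lambda$.*
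2. *If $M$ is smooth and $n\neq4,5$, then for every $\varepsilon$ an $\varepsilon$-isotopy carries $\Lambda$ to a regular lamination.*

*Proof.* Choose a locally finite sequence of lamination charts $O_i$, and compact sets $K_i\subset\Lambda\cap O_i$ covering $\Lambda$. Apply Proposition 6 successively in $O_i$, with $K=K_i$ and $C=O_i\cap(K_1\cup\dots\cup K_{i-1})$. The $i$-th step changes the germ of the structure only in a compact subset of $O_i$. By local finiteness the structures stabilize along each $K_i$, and $\Lambda$ is regular for the limit $\sigma_\infty$.

For $n\le4$, start with the empty structure. This proves (1). For $n\le3$, use (LD) to extend $\sigma_\infty$ over $M$ and to find an $\varepsilon$-isotopy ending at a diffeomorphism from $\sigma_\infty$ to the given structure. This proves (2) for $n\le3$.

For $n\ge6$, start with the given structure $\sigma$. The $i$-th step pulls back by a homeomorphism $h_i$ compactly supported in $O_i$. Let $h_{i,s}$ be its Alexander isotopy in $O_i$. The infinite composition
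$$H_s=h_{1,s}\circ h_{2,s}\circ\cdots$$
agrees near each point with all sufficiently long finite compositions, uniformly in $s$. Hence $(x,s)\mapsto(H_s(x),s)$ is an open embedding of $M\times[0,1]$ into itself. We do not need it to be surjective.

Pulling back $\sigma\times[0,1]$ gives a smooth structure on $M\times[0,1]$ whose ends are $\sigma$ and $\sigma_\infty$. Apply (CI) with $D=M$ and with $\sigma_\infty$ as the bottom end, and restrict the isotopy to the other end. We obtain an $\varepsilon$-isotopy ending at a diffeomorphism $(M,\sigma_\infty)\to(M,\sigma)$. ∎

## 5. From regular to Lipschitz regular

In this section $n$ is arbitrary. Given a smooth line field $\xi$, a complete Riemannian metric and a local orientation of $\xi$, write $\phi_z$ for the unit-speed flow along $\xi$.

**Lemma 8.** *A regular lamination $\Lambda$ extends to a regular foliation of an open neighbourhood, transverse to a smooth line field.*

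*Proof.* The tangent field of $\Lambda$ is continuous, so some open $U_0\supset\Lambda$ carries a smooth line field $\xi$ transverse to $\Lambda$. Give $U_0$ a complete metric.

For $x\notin\Lambda$, let $d_\pm(x)\in(0,\infty]$ be the distances to $\Lambda$ along $\xi$ in the two directions. If $d_\pm(x)$ is finite, the first plaque hit is isolated on the side of arrival. Then $d_\pm$ is, near $x$, the hitting time of that one plaque, and so is smooth. Also, the sets $\{d_\pm>2\}$ are open.

Choose a smooth function $\theta$ with $\theta(d)=d$ on $[0,1]$, with $\theta'>0$ on $[0,2)$, and constant on $[2,\infty]$. Let $U$ be the open set of points at distance $<2$ from $\Lambda$ along $\xi$. On $U\setminus\Lambda$, the function
$$q=\theta(d_-)/\theta(d_+)$$
is smooth and has positive derivative along $\xi$. Reversing the orientation of $\xi$ replaces $q$ by $1/q$. So its level sets define a smooth foliation of $U\setminus\Lambda$.

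We check that this fits with $\Lambda$. Near a point of $\Lambda$, apply Lemma 2 with $\tau(y,z)=\phi_z(y)$, and consider each side of the plaque $z=0$ separately.

If plaques accumulate on that side, all nearby gaps are shorter than $1$. The level sets of $q$ in such a gap are the graphs of the convex combinations of its two bounding functions. If plaques do not accumulate on that side, say $z>0$, then $q=z/\theta(d_+)$ there. This extends smoothly to $z=0$, with $q=0$ and $\partial_zq>0$.

In both cases we obtain an increasing family of graphs, continuous in $C^\infty$, filling a half-neighbourhood. These families are the required foliation charts. ∎

### Proof of Theorem B

Let $\mathcal F$, $U$ and $\xi$ be given by Lemma 8, and fix a complete Riemannian metric on $U$.

By Lemma 2, $U$ is covered by *boxes*. A box is an open set $\{(y,u_t(y)):y\in B,\ t\in J\}$ in smooth coordinates $(y,z)$, where $B$ is an open ball, $J$ is an open interval, and $\partial_z$ is a unit vector along $\xi$. The graphs of the $u_t$ are plaques, and $t\mapsto u_t$ is increasing and continuous into $C^\infty(B)$.

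**Step 1: a quasi-invariant measure.** Take a countable locally finite cover by boxes $O_i$, with plaque parameters $\pi_i:O_i\to J_i$. Near each point of $O_i\cap O_j$ we have $\pi_j=\gamma\circ\pi_i$ for a homeomorphism $\gamma$ between open subintervals. Countably many such maps suffice. List them and their inverses as $\gamma_1,\gamma_2,\dots$.

Let $\lambda$ be a finite nonatomic measure of full support on $\bigsqcup J_i$. Put
$$P=\sum_{l\ge1}2^{-l-1}(\gamma_l)_*,\qquad \nu=\sum_{k\ge0}P^k\lambda,$$
where each measure is restricted to the domain of $\gamma_l$ before being pushed forward. The operator $P$ at least halves total mass. So $\nu$ is finite, nonatomic and of full support, and $P\nu\le\nu$. Thus $(\gamma_l)_*\nu\le2^{l+1}\nu$. As the list is closed under inverses, each $\gamma_l^*\nu$ has a density with respect to $\nu$ that is bounded above and below by positive constants.

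Let $\psi_i$ be a smooth partition of unity subordinate to $\{O_i\}$. On each integral curve of $\xi$, define the measure
$$\mu=\sum_i\psi_i\,\pi_i^*\nu .$$

About any point, take a small sub-box of some $O_{i_0}$ that lies in every $O_i$ for which it meets $\operatorname{supp}\psi_i$. Choose it so that there are finitely many such $i$, and each such $\pi_i$ is $\gamma_l\circ\pi_{i_0}$ for a single $l$. Reparametrize its plaques so that $d\nu=dt$. On the vertical segment over $y$ we then have
$$d\mu=w(y,t)\,dt,\qquad w(y,t)=\sum_i\psi_i(y,u_t(y))\,w_i(t),$$
where the $w_i$ are Borel functions bounded above and below by positive constants. Hence $w$ is smooth in $y$, and on compact subsets of the box
$$w\ge c>0,\qquad|\partial_y^\alpha w|\le C_\alpha\quad\text{for all }\alpha. \tag{3}$$
Call such a box *good*. Multiplying $\mu$ by a positive smooth function on $U$ preserves (3).

**Step 2: choose the scale.** Choose a continuous $r:U\to(0,1)$ so small that each segment $\phi_{[-r(x),r(x)]}(x)$ lies in a good box. Require also that it lie within distance less than $\min\{\varepsilon(x),\tfrac12d(x,M\setminus U)\}$ of $x$, in the metric of $M$.

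By (3), the $\mu$-masses of the two halves of this segment have positive lower bounds, locally in $x$. By completeness, the set of $x$ whose segments meet a given compact set is relatively compact. So after multiplying $\mu$ by a sufficiently large smooth function, we may assume that both halves always have mass $>1$.

**Step 3: mollify.** Fix a smooth even function $\kappa$ of integral $1$, positive on $(-1,1)$ and zero elsewhere. Let $m_x(z)$ be the signed $\mu$-mass of the parametrized segment from $x$ to $\phi_z(x)$. Define
$$b(x)=\int z\,\kappa(m_x(z))\,dm_x(z),\qquad h_s(x)=\phi_{s\,b(x)}(x),\quad 0\le s\le1.$$
Then $|b(x)|<r(x)$. Since $\kappa$ is even, $h_s$ does not depend on the local orientation of $\xi$.

Fix $x=(y_0,u_{t_0}(y_0))$, and work in a good box containing its segment. Put
$$F(y,t)=\int_{t_0}^tw(y,t')\,dt',\qquad \Psi(y,m)=\int\kappa\big(m-F(y,t')\big)\,u_{t'}(y)\,w(y,t')\,dt'.$$
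Near $x$ we have
$$h_1(y,u_t(y))=\big(y,\Psi(y,F(y,t))\big). \tag{4}$$

For $(y,m)$ near $(y_0,0)$, the integrand of $\Psi$ is supported in a fixed compact interval of $t'$. All its $(y,m)$-derivatives are bounded, by (3) and the continuity of $u_{t'}$ in $C^\infty$. Therefore $\Psi$ is smooth there.

Define the continuous strictly increasing function $Z_y$ by $Z_y(F(y,t))=u_t(y)$. Then $\Psi(y,\cdot)=\kappa*Z_y$, so
$$\partial_m\Psi(y,m)=\int\kappa(m-m')\,dZ_y(m')>0. \tag{5}$$

By (4) and (5), $h_1$ is continuous and strictly increasing along each integral curve of $\xi$. In the arc-length parameter on the universal cover of that curve, $h_s$ is a convex combination of $h_1$ and the identity, and has bounded displacement. So $h_s$ is a bijection of each curve.

By the choice of $r$, the family $h_s$ extends continuously by the identity to $M$. By invariance of domain, it is an ambient isotopy, and it is an $\varepsilon$-isotopy.

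By (5), the map $(y,m)\mapsto(y,\Psi(y,m))$ gives smooth coordinates near $h_1(x)$. By (4), the plaques of $h_1(\mathcal F)$ in these coordinates are the graphs $m=F(y,t)$. Integrating (3) gives
$$|F(y,t)-F(y,s)|\ge c|t-s|,\qquad|\partial^\alpha_y(F(y,t)-F(y,s))|\le C_\alpha|t-s|. \tag{6}$$
This is (1). So $h_1(\mathcal F)$ and its sublamination $h_1(\Lambda)$ are Lipschitz regular.

**Step 4: approximation.** Suppose $\Lambda$ is a foliation of a closed manifold. Replace $\mu$ by $R\mu$, with $R$ a large constant. In the original coordinates, the new plaques are graphs $v^R_t$ with
$$(v^R_t-u_t)(y)=\int R\,\kappa\big(R(F(y,t)-F(y,t'))\big)\,(u_{t'}-u_t)(y)\,w(y,t')\,dt'.$$
On the support of the integrand, $|t-t'|\le1/(cR)$. By (6), every $y$-derivative of $R(F(y,t)-F(y,t'))$ is bounded there independently of $R$. Hence, on compact subsets of the box,
$$\|v_t^R-u_t\|_{C^k}\le C'_k\sup_{|t'-t|\le1/(cR)}\|u_{t'}-u_t\|_{C^k}\longrightarrow0$$
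uniformly in $t$ as $R\to\infty$. By compactness of $M$, the tangent fields converge uniformly. ∎

### Proofs of Theorems A and C

Theorem A follows from Proposition 7(2) and Theorem B. Take the first isotopy to be an $\varepsilon/2$-isotopy, ending at $g$, and the second to be an $(\varepsilon\circ g^{-1})/2$-isotopy.

For Theorem C, Proposition 7(1) gives a smooth neighbourhood in which $\Lambda$ is regular. Apply Theorem B in that neighbourhood, and pull the structure back by the final homeomorphism.

If $\Lambda$ is a foliation, this smooths the whole manifold and provides a transverse line field. A closed foliated 4-manifold is therefore smoothable and has Euler characteristic zero. The converse is Thurston's theorem [T2] that a closed connected smooth manifold of Euler characteristic zero has a smooth codimension-one foliation. ∎

## 6. Sharpness: proof of Theorem D

We use Freedman's classification and the fact that oriented connected sums of topological 4-manifolds are well defined [FQ]. Let $Z_1$ be the closed simply connected topological 4-manifold with intersection form $-E_8$, and put $Z_2=Z_1\#3(S^2\times S^2)$. Then $Z_1\#Z_2$ is homeomorphic to the $K3$ surface.

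**Dimension five.** The manifold $Z_1\#Z_1$ has zero Kirby–Siebenmann invariant, so $(Z_1\#Z_1)\times S^1$ is smoothable [KS]. Foliate it by the copies of $Z_1\#Z_1$. Their intersection form is definite and not diagonalizable, so they admit no smooth structure, by Donaldson's theorem [D].

**Dimension four.** The spin manifold $K3\#12(S^1\times S^3)$ has Euler characteristic zero, so it has a smooth foliation [T2]. Turbulize along two disjoint closed transversals, and remove the interiors of the two resulting Reeb components $S^1\times D^3$. Glue the two boundary leaves compatibly with the orientation and spin structure. This is possible because the Gluck twist exchanges the two spin structures on $S^1\times S^2$.

We obtain a closed smooth spin manifold $X$, with a foliation having a nonseparating leaf $Y\cong S^1\times S^2$. Homotopic circles in a 4-manifold are isotopic, so the two circles can be isotoped off the simply connected summand. Hence $X=X'\#K3$ with $Y\subset X'$.

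Choose a bicollar $Y\times[-1,1]\subset X'$, and a smooth ball $B$ in its interior meeting both sides of $Y$. Since $X'\setminus Y$ is connected, $(X,Y)$ is homeomorphic to $(X'\#Z_1\#Z_2,Y)$, where $Z_1$ is attached inside $B$ below $Y$ and $Z_2$ is attached inside $B$ above $Y$.

Smooth $B\#Z_1\#Z_2$ as a punctured $K3$ surface. This gives a second smooth structure $\sigma$ on $X$, for which $Y'=Y\times\{-1\}$ is smooth. The hypersurfaces $Y'$ and $Y$ cobound $(Y\times I)\#Z_1$, which has signature $-8$.

Suppose an ambient isotopy makes $Y$ smooth for $\sigma$. Lift it to the infinite cyclic cover dual to $Y$, and fix a lift $\tilde Y$. By the isotopy extension theorem [EK], the motion of $\tilde Y$ is realized by a compactly supported ambient isotopy. Choose a lift $\tilde Y'$ of $Y'$ below $\tilde Y$ and below this support.

The region between $\tilde Y'$ and $\tilde Y$ has signature $-8+j\operatorname{sign}(X)$ for some integer $j$. By Rokhlin's theorem, a closed smooth spin 4-manifold has signature divisible by $16$, so this number is $8$ modulo $16$.

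After the isotopy, the region is a compact smooth spin manifold bounded by two copies of $S^1\times S^2$. Both spin structures on $S^1\times S^2$ extend over $S^1\times D^3$. Capping off gives a closed smooth spin 4-manifold of signature $8$ modulo $16$, contradicting Rokhlin's theorem. This proves (a).

**Regularity.** Following [T1], let
$$G=\langle x,y,z\mid x^2=y^3=z^7=xyz\rangle\subset\widetilde{\mathrm{PSL}}_2(\mathbb R).$$
This group is perfect, and it acts on $\mathbb R$ with its centre acting by nontrivial translations. Extend the action to $S^1=\mathbb R\cup\{\infty\}$, and suspend it using a surjection from the genus-three surface group onto $G$.

The fixed point $\infty$ gives a compact leaf whose holonomy group is a nontrivial quotient of $G$, and so is finitely generated and perfect. By Thurston's stability theorem [T1], a nontrivial finitely generated group of orientation-preserving $C^1$ germs of $(\mathbb R,0)$ has a nonzero homomorphism to $\mathbb R$. A foliation with a $C^1$ tangent field has $C^1$ holonomy, so our foliation is not homeomorphic to one. Taking the product with $T^{n-3}$ proves (b). ∎
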